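\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.7cm]{geometry}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\g{\mathfrak g}
\newcommand\h{\mathfrak h}
\newcommand\q{\mathfrak q}
\newcommand\m{\mathfrak m}
\newcommand\Par{\mathfrak P}
\newcommand\Bim{\mathfrak B}
\newcommand\U{\mathcal U}
\newcommand\Walg{\mathcal W}
\newcommand\A{\mathcal A}
\newcommand\B{\mathcal B}
\newcommand\E{\mathcal E}
\newcommand\N{\mathcal N}
\newcommand\V{\mathcal V}
\newcommand\Str{\mathcal O}
\newcommand\oo{\mathfrak o}
\newcommand\Orb{\mathbb O}
\newcommand\tO{\widetilde{\mathbb O}}
\newcommand\Weyl{\mathbf A}
\newcommand\F{\operatorname{F}}
\newcommand\gr{\operatorname{gr}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\sHom{\mathcal Hom}
\newcommand\sEnd{\mathcal End}
\newcommand\Ann{\operatorname{Ann}}
\newcommand\Spec{\operatorname{Spec}}
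\newcommand\Frac{\operatorname{Frac}}
\newcommand\Mat{\operatorname{Mat}}
\newcommand\Red{\operatorname{Red}}
\newcommand\mult{\operatorname{mult}}
\newcommand\ad{\operatorname{ad}}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\title{1-dimensional representations and translation for W-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Every finite W-algebra has a 1-dimensional representation. We prove that there
are enough such representations to produce, by translation, every finite
dimensional irreducible module with trivial Schur multiplier. There is no
restriction on the Lie type, the nilpotent element or the central character.
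The required 1-dimensional module comes from a quantization of a nilpotent
cover. Hence the corresponding primitive ideal lies in the two-sided cell of a
completely prime one, and its Goldie field is the fraction field of that
quantization. The proof rests on a theorem about vector bundles on quantized
punctured Kleinian singularities, obtained from noncommutative versions of
Tsen's dimension count and of bend-and-break.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{W-algebras, translations and 1-dimensional representations}
Let $G$ be a simply connected semisimple group over $\C$ with Lie algebra $\g$,
and put $\U=U(\g)$. Fix an $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\g$, and put
$\Orb=Ge$ and $Q=Z_G(e,h,f)$. Let $\Walg=U(\g,e)$ be the finite W-algebra of
\cite{P1}. The group $Q$ acts on $\Walg$. By \cite{L2}, the map
$V\mapsto\Ann(V)^\dagger$ identifies $Q$-orbits of finite dimensional irreducible
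$\Walg$-modules with primitive ideals of $\U$ whose associated variety is
$\overline\Orb$.

Premet conjectured in \cite{P2} that $\Walg$ always has a 1-dimensional module.
This was established in \cite{L1,P3,L3,GRU,P4}. The 1-dimensional modules are
the ones within reach of the orbit method. They give completely prime ideals,
they are preserved by parabolic induction \cite{L3}, and they can be constructed
by quantizing covers of $\Orb$ \cite{L6,LMM}. For classical $\g$, Topley \cite{T}
showed that the orbit method map of \cite{L6} yields all the corresponding
primitive ideals.

This paper asks how much of the finite dimensional representation theory of
$\Walg$ is controlled by 1-dimensional modules. A finite dimensional $G$-module
$E$ defines an exact \emph{translation functor} $V\mapsto E\star V$ on
$\Walg$-modules. It multiplies dimensions by $\dim E$, and the Skryabin
equivalence turns it into tensoring with $E$; see \cite{Go}. Call two finite
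dimensional irreducible modules \emph{linked} if each is a composition factor of
a translate of the other. For primitive ideals the analogous classes are the
two-sided cells. Premet's conjecture says that \emph{some} linkage class contains
a 1-dimensional module. We determine \emph{which} classes do.

For integral central characters, suitable 1-dimensional modules were found by
case-by-case methods in \cite{McG,L4,L5}, and they are a key input to the
computation of Goldie ranks in \cite{L4}. For other central characters there is
an obstruction. Let $Q_V\subset Q$ be the stabilizer of the isomorphism class of
a finite dimensional irreducible module $V$. It has finite index in $Q$, and its
action on $\Walg/\Ann V$ gives a homomorphism $Q_V\to\operatorname{PGL}(V)$. We
call $V$ \emph{linearizable} if this homomorphism lifts to a rational
representation of $Q_V$, that is, if the Schur multiplier studied by Losev and
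Panin \cite{LP} is trivial. Modules of dimension 1 are linearizable.

\subsection{Main results}
A subgroup $H\subset Q$ of finite index defines a cover $\tO\to\Orb$. The filtered
quantizations $A_\lambda$ of $\C[\tO]$ are indexed by the points of a finite
dimensional vector space $\Par_H$. Each of them gives an $H$-stable
1-dimensional $\Walg$-module $\chi_\lambda$; see Subsection \ref{SS_chi}.

\begin{Thm}\label{Thm_main}
Let $V$ be a finite dimensional irreducible linearizable $\Walg$-module, and put
$H=Q_V$. Then there are $\lambda\in\Par_H$ and finite dimensional $G$-modules
$E,E'$ such that $V$ is a quotient of $E\star\chi_\lambda$ and $\chi_\lambda$ is
a quotient of $E'\star V$.
\end{Thm}

\begin{Cor}\label{Cor_class}
A linkage class contains a 1-dimensional module if and only if it contains a
linearizable module.
\end{Cor}

In terms of enveloping algebras we obtain the following.

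\begin{Cor}\label{Cor_ideal}
In the situation of Theorem \ref{Thm_main}, put $J=\Ann(V)^\dagger$. One can
choose $\lambda$ so that, in addition:
\begin{enumerate}
\item there is a Harish-Chandra bimodule whose left annihilator is $J$ and whose
right annihilator is the completely prime primitive ideal
$\ker(\U\to A_\lambda)$;
\item $\Frac(\U/J)\cong\Mat_{\dim V}(\Frac A_\lambda)$.
\end{enumerate}
\end{Cor}

So, up to translation, the orbit method reaches all primitive ideals with trivial
multiplier, whatever their Goldie rank, and it gives their Goldie fields. The
size of the matrices in (2) agrees with the conjecture made in \cite{LP}.

All finite dimensional irreducible modules are linearizable in types $A$ and
$G_2$. The order of the multiplier of $V$ divides $\dim V$, and in types $B,C,D$
it is a power of $2$ \cite[Section 1.2]{LP}. So in these types the theorem covers
every irreducible module of odd dimension. The hypothesis cannot be dropped
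(Remark \ref{Rem_sharp}), and we prove nothing about linkage classes that have no
linearizable member.

Here is the plan of the proof. Following \cite{LP}, we turn modules into sheaves
on $\tO$. Two modules are linked once a certain sheaf has global sections, and
this can be tested on two-dimensional slices. For bimodules over the algebras
$A_\lambda$, this reduction is due to Losev \cite{L7}. So is the idea of studying
a Kleinian slice through the simple Lie algebra of the same type. We adapt both.

The new difficulty is that the algebra attached to $V$ on a slice is not a
quantization of that slice. It is a filtered deformation of a subalgebra of finite
codimension in a matrix order. Theorem \ref{Thm_local} links every such algebra to
a genuine quantization. Its proof has two steps.
\begin{itemize}
\item We lower the rank to one by Tsen's dimension count, with the determinant of
Sato and Kashiwara \cite{SK} in place of the reduced norm.
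\item We remove the finite codimension by deforming a line bundle and letting it
degenerate. The deformation is a KP-type flow, compare \cite{Mu}. The
degeneration is modelled on Mori's bend-and-break and on the compactified moduli
spaces of ideals in \cite{BGK,NS}.
\end{itemize}

\subsection{Content of this paper}
Section \ref{S_not} fixes notation and lists the facts about W-algebras that we
use. Section \ref{S_local} proves the theorem on Kleinian singularities and does
not involve $\g$. Section \ref{S_global} constructs the sheaves on $\tO$ and
compares them with their restrictions to slices. The main results are proved in
Section \ref{S_proof}.

\section{Notation and conventions}\label{S_not}
{\bf Filtrations.} Filtrations $\F_k$ are increasing and exhaustive. We put $\g$
in degree $2$, so that commutators in the Rees algebra $\U_\hbar$ are divisible by
$\hbar^2$. The algebra $\Walg$ carries the Kazhdan filtration. Its generators have
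degree at least $2$, and $\q=\operatorname{Lie}Q$ embeds in $\F_2\Walg$. We
identify $\g$ with $\g^*$. We assume $e\ne0$, since otherwise the results are
obvious.

{\bf Facts about W-algebras.} We use the following results of \cite{L1,L2}; see
also \cite[Subsection 4.2]{L3}.
\begin{enumerate}
\item[(W1)] Let $\U_\hbar^\wedge$ and $\Walg_\hbar^\wedge$ be the completions of
the Rees algebras at $e$. Let $\Weyl_\hbar^\wedge$ be the completed Weyl algebra of
$T_e\Orb$. There is a $Q\times\C^\times$-equivariant isomorphism
\[
\U_\hbar^\wedge\cong\Weyl_\hbar^\wedge\widehat\otimes_{\C[[\hbar]]}\Walg_\hbar^\wedge
\]
compatible with the quantum comoment maps for $Q$.
\item[(W2)] For a Harish-Chandra $\U$-bimodule $\Bim$ with a good filtration, the
completed Rees bimodule is the tensor product of $\Weyl_\hbar^\wedge$ with the
completed Rees bimodule of a $Q$-equivariant $\Walg$-bimodule $\Bim_\dagger$. The
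functor $\bullet_\dagger$ is exact, and
$E\star V=(E\otimes\U)_\dagger\otimes_\Walg V$.
\item[(W3)] Let $V$ be finite dimensional and irreducible. The Rees ideal of
$J=\Ann(V)^\dagger$ is the annihilator in $\U_\hbar$ of
$\Weyl_\hbar^\wedge\otimes V$. The multiplicity of $\U/J$ on $\Orb$ is
$\mult(\U/J)=[Q:Q_V](\dim V)^2$.
\end{enumerate}
In (W3) and below, a finite dimensional $\Walg$-module is placed in filtration
degree $0$.

\section{Bundles on quantized Kleinian singularities}\label{S_local}
\subsection{Defects and linkage}\label{SS_defect}
Let $\Sigma=\Spec R$ be a two-dimensional symplectic singularity, where $R$ is
positively graded and the bracket has degree $-2$. Put
$\Sigma^\times=\Sigma\setminus\{0\}$. Passing to the universal cover of
$\Sigma^\times$, we can write $\Sigma=\C^2/\Gamma$. Here
$\Gamma\subset\operatorname{SL}_2$ is finite, possibly trivial, and the two
coordinates have positive rational degrees $d_1,d_2$ with $d_1+d_2=2$. It follows
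that:
\begin{itemize}
\item $H^1(\Sigma^\times,\Str)$ lives in degrees $\le-2$;
\item nonzero homogeneous 1-forms on $\Sigma^\times$ have positive degree;
\item up to shift, there are finitely many graded line bundles on $\Sigma^\times$.
\end{itemize}
Every graded torsion free coherent sheaf on $\Sigma^\times$ is locally free. We use
the conical topology on $\Sigma^\times$, and fix a cover by two conical affine open
sets $U_1,U_2$ with intersection $U_{12}$.

A \emph{quantization} of $\Sigma^\times$ is a sheaf $\A$ of complete and separated
$\Z$-filtered algebras with $[\F_i,\F_j]\subset\F_{i+j-2}$, together with a Poisson
isomorphism $\gr\A\cong\Str$. A \emph{bundle} is a complete and separated filtered
right $\A$-module $M$ such that $\gr M$ is a nonzero vector bundle. For bundles
$M,N$ we have $\gr\sHom(M,N)=\sHom(\gr M,\gr N)$. On global sections there is only
an inclusion
\[
\gr\Hom(M,N)\subset\Hom(\gr M,\gr N).
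\]

\begin{defi}
The codimension $\delta(M,N)\in\Z_{\ge0}\cup\{\infty\}$ of this inclusion is the
\emph{defect} of the sheaf $\sHom(M,N)$. A bundle $M$ is \emph{algebraic} if
$\delta(M,M)<\infty$. A bundle $N$ is \emph{linked} to an algebraic bundle $M$ if
$\delta(M,N)<\infty$.
\end{defi}

\begin{Lem}\label{Lem_link}
Let $M$ be algebraic and put $B=\End M$.
\begin{enumerate}
\item A bundle is linked to $M$ if and only if it has the form $P\otimes_BM$ for a
finitely generated right $B$-module $P$ with a good filtration. In this case one
can take $P$ to be the module of homomorphisms from $M$.
\item Such bundles are algebraic, and linkage is an equivalence relation.
\item If $I\subset B$ is a nonzero right ideal with the induced filtration, then
$IM$ is a bundle linked to $M$.
\end{enumerate}
\end{Lem}
\begin{proof}
The algebra $\gr B$ agrees with $\End(\gr M)$ in large degrees. So it is
noetherian, and the microlocalization of $B$ to $\Sigma^\times$ is $\sEnd M$.
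Microlocalization is exact and commutes with $\gr$ on modules with good
filtrations \cite{AVV}. If $\delta(M,N)<\infty$, the evaluation map
$\Hom(M,N)\otimes_BM\to N$ is therefore an isomorphism. Conversely, if
$N=P\otimes_BM$, then $\gr P\to\Hom(\gr M,\gr N)$ is an isomorphism on
$\Sigma^\times$, so its cokernel is finite dimensional. This proves (1).

Choose a strict surjection onto $P$ from a filtered free module. It embeds
$\Hom_B(P,B)$ in a filtered free left module. With the induced filtration,
$\Hom_B(P,B)$ microlocalizes to $\sHom(N,M)$. As before, $\delta(N,M)<\infty$.
Composing homomorphisms, we see that finiteness of $\delta(N,M)$ and of
$\delta(M,N')$ implies finiteness of $\delta(N,N')$. This proves (2). Part (3)
follows because $\gr(IM)\subset\gr M$ is torsion free.
\end{proof}

All of this makes sense over any field $K\supset\C$: one extends scalars and
completes. For fixed $k$, the space of sections of $\F_k\sHom(M,N)$ equals that of
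$\F_k/\F_{-m}$ for all $m\gg0$. So global sections and defects are compatible with
field extensions.

Let $\widetilde\Sigma$ be the minimal resolution, put
$\h_\Sigma^*=H^2(\widetilde\Sigma,\C)$, and let $W_\Sigma$ be the corresponding
Weyl group. By \cite[Theorem 3.4]{L6}, every filtered quantization of $R$ is the
algebra of global sections of a quantization of $\widetilde\Sigma$. Moreover, the
period identifies the isomorphism classes of filtered quantizations of $R$ with
$\h^*_\Sigma/W_\Sigma$.

\begin{defi}
A line bundle $L$ is \emph{normalized} if $\gr L\cong\Str$ and $\delta(L,L)=0$.
Then $\End L$ is a filtered quantization of $R$. Its class in
$\h_\Sigma^*/W_\Sigma$ is the \emph{parameter} of $L$.
\end{defi}

\begin{Thm}\label{Thm_local}
Every algebraic bundle is linked to a normalized line bundle.
\end{Thm}

The proof is completed in Subsection \ref{SS_bend}.

\subsection{Coordinates of line bundles}\label{SS_coord}
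Let $\E$ be a quantization of $\Sigma^\times$. For each $j>0$ choose a subspace
$C_j\subset\F_{-j}\E(U_{12})$ that maps isomorphically onto the finite dimensional
space $H^1(\Sigma^\times,\Str)_{-j}$.

Let $S$ be a commutative $\C$-algebra. A line bundle over $\E_S$ with trivialized
associated graded is given by a cocycle $g\in1+\F_{-1}\E_S(U_{12})$, up to
multiplication by the groups $1+\F_{-1}\E_S(U_i)$. By successive approximation,
$g$ is equivalent to a cocycle
\begin{equation}\label{eq_normal}
1+\sum_{j>0}c_j,\qquad c_j\in C_j\otimes S.
\end{equation}
This form is unique, since $R$ has no elements of negative degree. We call the
coefficients of the $c_j$ in fixed bases the \emph{coordinates} of the bundle. They
are functorial in $S$. They do not depend on the trivialization, which is unique up
to $S^\times$.

\begin{Lem}\label{Lem_rigid}
Normalized line bundles $L,L'$ with the same parameter are isomorphic.
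\end{Lem}
\begin{proof}
Put $\E=\sEnd L$. Let $g$ be the cocycle \eqref{eq_normal} of $\sHom(L,L')$, and
suppose that $g\ne1$. Let $\eta$, of degree $-j$, be the symbol of $g-1$. It is not
a coboundary.

An isomorphism of quantizations $\sEnd L'\cong\E$ gives automorphisms $\varphi_i$ of
$\E|_{U_i}$ with $\gr\varphi_i=\operatorname{id}$ and
$\varphi_1=\operatorname{Ad}(g)\varphi_2$. Suppose that both
$\varphi_i-\operatorname{id}$ lower the filtration by at least $l\ge1$. Their terms
of degree $-l$ are symplectic vector fields $v_1,v_2$. The leading term of
$\operatorname{Ad}(g)-\operatorname{id}$ is $\{\eta,\cdot\}$, of degree $-j-2$.

If $l<j+2$, then $v_1=v_2$ corresponds to a closed 1-form on $\Sigma^\times$ of
degree $2-l$. So either it vanishes, or $l=1$ and $v_i=\{u,\cdot\}$ with
$u\in R_1$. In the second case lift $u$ to $\hat u\in\End L$ and compose both
$\varphi_i$ with $\exp(-\ad\hat u)$. Thus we may assume that $l=j+2$.

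Now $v_1-v_2=\{\eta,\cdot\}$. The closed 1-forms corresponding to $v_i$ have degree
$-j\ne0$, so they are exact. Hence $\eta$ is a coboundary, a contradiction.
\end{proof}

\subsection{Reduction to rank one}
Microlocalize $\A$ at all nonzero homogeneous functions. The result is a complete
filtered skew field $\mathbb D$. For a square matrix $a$ over $\mathbb D$, let
$\det a$ be the symbol of its Dieudonn\'e determinant. This is a homogeneous rational
function on $\Sigma$. It is zero, and of degree $-\infty$, exactly when $a$ is
singular.

Choose integers $r_i,s_j$ with $a_{ij}\in\F_{r_i+s_j}$. Let $\sigma$ be the matrix of
symbols in these degrees, and put $w=\sum r_i+\sum s_j$. Gaussian elimination gives
\begin{equation}\label{eq_det}
\deg\det a\le w,\ \text{ with equality iff }\det\sigma\ne0,
\ \text{ and then }\det a=\det\sigma .
\end{equation}
An endomorphism of a bundle $M$ acts on the vector space $M\otimes\mathbb D$, so it
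has a determinant. Part (1) of the next lemma is the regularity theorem of
\cite{SK} in our setting.

\begin{Lem}\label{Lem_det}
Let $M$ be a bundle, $B=\End M$, and $a\in B\otimes K$ for a field $K\supset\C$.
\begin{enumerate}
\item We have $\det a\in R\otimes K$.
\item Let $\oo\supset\C$ be a discrete valuation ring with fraction field $K$, and
suppose that $a\in B\otimes\oo$. Denote reduction modulo the maximal ideal by a bar.
Then $\det a\in R\otimes\oo$ and $\deg\det\bar a\le\deg\det a$. The inequality is
strict if $\det a\neq 0$ and $\overline{\det a}=0$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $S$ be the graded localization of $R\otimes K$ at a homogeneous prime of height
one, or that of $R\otimes\oo$ at the uniformizer. The homogeneous elements of $S$ are
totally ordered by divisibility. Let $\Lambda$ be the corresponding
microlocalization, so that $\gr\Lambda=S$. Over $\Lambda$ the bundle is free, and $a$
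is a matrix. Choose $r_i,s_j$ as above.

If $\det\sigma=0$, then one row of $\sigma$ is a homogeneous $S$-linear combination of
the others. Lift this relation to an elementary row operation over $\Lambda$. After
the operation one of the $r_i$ can be decreased by $1$, and $\det a$ is unchanged.
Repeat.

By \eqref{eq_det}, if $a$ is nonsingular, the process stops at $w=\deg\det a$, and
then $\det a=\det\sigma\in S$. As $R\otimes K$ is normal, this proves (1) and the
first claim of (2). If $a$ is singular, the process never stops. In case (2) all the
row operations can be reduced modulo the uniformizer. Applying \eqref{eq_det} to the
reduced matrices gives the remaining claims.
\end{proof}

\begin{Prop}\label{Prop_Tsen}
Every algebraic bundle is linked to a line bundle.
\end{Prop}
\begin{proof}
Let $M$ be algebraic of rank $n\ge2$, and put $B=\End M$. It suffices to find a
nonzero $a\in B$ with $\det a=0$. Indeed, $aM$ then has smaller rank and is linked to
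$M$ by Lemma \ref{Lem_link}, so we can use induction. Suppose there is no such $a$.

{\it Step 1.} We claim that for every $k\ge 0$
\begin{equation}\label{eq_count}
\dim\F_kB\le\sum_{j=0}^{nk}\dim R_j.
\end{equation}
Let $T\subset\F_kB$ be an irreducible closed cone of positive dimension, with generic
element $a_T\in B\otimes\C(T)$. Apply Lemma \ref{Lem_det}(2) to a divisorial valuation
centered at a nonzero point of $T$. We get $\det a_T\ne0$. Hence
$\det a_T\in R_j\otimes\C(T)$ for some $j=j(T)$ with $0\le j\le nk$.

By the same lemma, the $\dim R_j$ coefficients of $\det a_T$ are regular functions on
the normalization of $T$. They are homogeneous of degree $n$, so they vanish at the
vertex. Choose a component of their common zero locus, and let $T'\subset T$ be its
image. Then $T'$ is an irreducible closed cone with $\dim T'\ge\dim T-\dim R_j$. If
$\dim T'>0$, apply Lemma \ref{Lem_det}(2) to a divisorial valuation centered at the
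generic point of the chosen component. We get $j(T')<j(T)$. Starting from $T=\F_kB$
and repeating until the dimension is zero, we obtain \eqref{eq_count}.

{\it Step 2.} Write $\gr M$ as the bundle associated with a graded $\Gamma$-module,
and apply Molien's formula. The Hilbert series of $\End(\gr M)$ at $t=e^{-s}$ equals
\[
n^2c\,(s^{-2}+s^{-1})+O(1),\qquad c=(d_1d_2|\Gamma|)^{-1}.
\]
It can have another double pole only at a root of unity acting trivially on $\Sigma$.
Since the bracket has degree $-2$, this root can only be $-1$. As $\delta(M,M)$ is
finite, there is a constant $\epsilon$ such that
\[
\dim\F_kB=\tfrac12n^2c\,(k^2+3k)+\epsilon(-1)^kk+O(1).
\]
The same formula holds for $R$, with $n=1$ and $\epsilon\in\{0,c/2\}$. So the right
side of \eqref{eq_count} is at most $\frac12c\,(n^2k^2+4nk)+O(1)$. Let $k\to\infty$
through a parity class with $\epsilon(-1)^k\ge0$. Then \eqref{eq_count} gives
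$3n^2\le4n$, which is false for $n\ge2$.
\end{proof}

\subsection{Removing the defect}\label{SS_bend}
\begin{Prop}\label{Prop_bend}
Every algebraic line bundle $L_0$ is linked to a line bundle $L$ with
$\delta(L,L)=0$.
\end{Prop}
\begin{proof}
Applying $\sHom(L_0,\bullet)$, we may replace $\A$ by $\B=\sEnd L_0$ and $L_0$ by $\B$.
Put $B=\Gamma(\B)$. Let $K\supset\C$ be a field and $L$ a line bundle linked to $\B_K$.
There is a nonzero map $L\to\B_K$, and its symbol is injective. So it identifies
$\Gamma(L)$ with a right ideal $I\subset B\otimes K$, carrying a shift of the induced
filtration. We have $L=I\B_K$.

{\it Step 1: choice of $L$.} Put $h_L(k)=\dim_K\F_k\Gamma(L)$. For $k\gg0$ we have
\begin{equation}\label{eq_h}
h_L(k)=\sum_{j\le k}\dim\Gamma(\gr L)_j-\delta(\B_K,L).
\end{equation}
Choose $p$ such that $\gr B$ has a system of parameters consisting of two elements of
degree $p$. Then $\bar h_L(k)=\sum_{i=0}^{p-1}h_L(pk+i)$ is a polynomial for $k\gg0$.

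Consider all pairs $(K,L)$ for which $\bar h_L-\bar h_\B$ is eventually a constant
$c(L)\in\Z$. Shifting the grading of $\gr L$ changes the linear term of $\bar h_L$. So
only finitely many $\gr L$ occur, and \eqref{eq_h} bounds $c(L)$ from above. Choose $L$
with $c(L)$ maximal.

We may take $K=\C$. Indeed, the filtered algebra $B$ is defined over a countable
subfield $k_0\subset\C$. The ideal $I$ is defined over a finitely generated extension of
$k_0$, and this extension embeds in $\C$ over $k_0$. The dimensions of the $\F_kI$ are
preserved.

Assume that $\delta(L,L)>0$. We will contradict the maximality of $c(L)$.

{\it Step 2: bending.} Put $\E=\sEnd L$, and choose a homogeneous $u\in R$ outside
$\gr\Gamma(\E)$. Since $H^1(\Sigma^\times,\Str)$ lives in negative degrees,
\begin{equation}\label{eq_split}
\F_k\E(U_{12})=\F_k\E(U_1)+\F_k\E(U_2)+\F_{-1}\E(U_{12})\qquad(k\ge-1).
\end{equation}
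So $u$ has lifts $u_i\in\E(U_i)$ with $u_2-u_1\in\F_{-1}$. Using \eqref{eq_split} at
each order in $t$, we find $g_i=1+tu_i+\cdots\in\E(U_i)[[t]]$ such that
\[
g=g_1^{-1}g_2\in1+t\F_{-1}\E(U_{12})[[t]].
\]
Let $L_m$ be the line bundle over $\C[t]/(t^m)$ obtained by regluing $L$ with $g$. The
coordinates of the bundles $\sHom(L,L_m)$ define elements of $t\C[[t]]$. They are not
all zero modulo $t^2$. Otherwise we could correct $u_1,u_2$ by elements of $\F_{-1}$ to
get a global lift of $u$. Let $L'$ be the line bundle over $K'=\C((t))$ with
$\gr L'\cong\gr L\otimes K'$ that has these coordinates.

We claim that $h_{L'}(k)\ge h_L(k)$ for $k\gg0$. For such $k$, every section of $\gr L$
of degree greater than $k$ lifts to $L$. Hence $H^1(\F_kL)\to H^1(L)$ is injective. If
we forget the filtrations, $g_1$ and $g_2$ identify $L_m$ with
$L\otimes\C[t]/(t^m)$. So the connecting homomorphism of
\[
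0\to\F_kL\to\F_kL_m\to\F_kL_{m-1}\to0
\]
becomes zero in $H^1(L)$, and is therefore zero. Thus
$\dim_\C\F_k\Gamma(L_m)=m\,h_L(k)$ for all $m$.

For $l\gg0$, consider the \v Cech complex of $\F_k/\F_{-l}$ for the bundle over
$\C[[t]]$ with our coordinates. Its terms are flat and its cohomology is finitely
generated. So it is quasi-isomorphic to a map of finite free modules, compatibly with
base change. Modulo $t^m$ this map has kernel of dimension at least $m\,h_L(k)$, for
every $m$. Hence its kernel over $K'$ has dimension at least $h_L(k)$. This proves the
claim.

It follows that $L'$ is linked to $\B_{K'}$ and $c(L')=c(L)$.

{\it Step 3: breaking.} The right ideal $\Gamma(L')$ is finitely generated. So it comes
from a right ideal $I_1\subset B\otimes K_1$, where $K_1\subset K'$ is finitely
generated over $\C$. From now on all induced filtrations are shifted as for
$\Gamma(L')$. The bundle $L_1=I_1\B_{K_1}$ has $\gr L_1\cong\gr L\otimes K_1$, and it
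has the same coordinates as $L'$. So these coordinates lie in $K_1$, and one of them is
nonconstant. Choose a discrete valuation ring $\oo\supset\C$ of $K_1$ that does not
contain this coordinate. Let $\kappa$ be its residue field.

Put $I_\oo=I_1\cap(B\otimes\oo)$, with the induced filtration. Let
$\bar I=I_\oo\otimes_\oo\kappa$, a right ideal of $B\otimes\kappa$. It has the good
filtration $\operatorname{G}_k=\F_kI_\oo\otimes_\oo\kappa$, and
\[
\dim_\kappa\operatorname{G}_k=h_{L'}(k),\qquad
\gr^{\operatorname{G}}\bar I=(\gr I_\oo)\otimes_\oo\kappa .
\]
Let $\mathcal G$ be the sheaf of ideals on $\Sigma^\times_\oo$ defined by $\gr I_\oo$.
It is flat over $\oo$, and its special fiber $\mathcal G_\kappa$ has generic rank one.

We claim that $\mathcal G_\kappa$ has nonzero torsion. Otherwise $\mathcal G$ is
invertible along the special fiber, and hence everywhere, as
$\operatorname{Proj}(R\otimes\oo)$ is proper over $\oo$. The special fiber is a principal
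prime divisor, so $\mathcal G\cong\gr L\otimes\oo$. Then the microlocalization of
$I_\oo$ is a line bundle over $\oo$ extending $L_1$. Thus all coordinates lie in $\oo$,
contrary to the choice of $\oo$.

{\it Step 4: comparison.} Microlocalize $\bar I$ at the generic point. We get a
one-dimensional space over a filtered skew field, on which any two good filtrations
differ by a shift. Let $\F'$ be the shift of the induced filtration on $\bar I$ that
agrees with $\operatorname{G}$ there. Since $\gr^{\F'}\bar I$ is torsion free,
$\operatorname{G}_k\subset\F'_k$ for all $k$.

The module $T=\bigoplus_k\F'_k/\operatorname{G}_k$ over the Rees algebra of
$B\otimes\kappa$ is finitely generated, killed by a power of $\hbar$, and zero at the
generic point of $\Sigma$. Hence $\dim T_k$ is eventually periodic with period $p$. The
kernel of $\hbar$ on $T$ is, up to shift, the kernel of
$\gr^{\operatorname{G}}\bar I\to\gr^{\F'}\bar I$. By Step 3 this kernel is infinite
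dimensional. So $\sum_{i=0}^{p-1}\dim T_{pk+i}$ is eventually a positive constant.

Let $L''=\bar I\B_\kappa$, with the filtration $\F'$. This line bundle is linked to
$\B_\kappa$. The difference $h_{L''}(k)-\dim\F'_k$ is eventually a nonnegative constant.
Therefore $c(L'')>c(L')=c(L)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_local}]
By Propositions \ref{Prop_Tsen} and \ref{Prop_bend}, we may start from a line bundle $L$
with $\delta(L,L)=0$. Then $\sEnd L$ extends to a quantization $\mathcal D$ of
$\widetilde\Sigma$. Extend $(\gr L)^{-1}$ to a graded line bundle $\ell$ on
$\widetilde\Sigma$. Twisting by an exceptional divisor, we may assume that $\ell$ is
ample, so that $H^1(\widetilde\Sigma,\ell)=0$.

The higher cohomology of $\Str_{\widetilde\Sigma}$ vanishes. Hence $\ell$ lifts to a right
$\mathcal D$-module $\mathcal L$, and $\gr\End\mathcal L=R$. So
$L'=\mathcal L|_{\Sigma^\times}\otimes_{\sEnd L}L$ is normalized. Finally,
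$\gr\Hom(L,L')$ contains $\Gamma(\widetilde\Sigma,\ell)$, which has finite codimension in
$\Gamma(\Sigma^\times,\ell)$. So $L'$ is linked to $L$.
\end{proof}

\section{Sheaves on nilpotent covers}\label{S_global}
Throughout this section $H\subset Q$ is a subgroup of finite index. Let $\widetilde H$ be
its product with the unipotent radical of $Z_G(e)$. Put $\tO=G/\widetilde H$ and
$X=\Spec\C[\tO]$, and let $\mu:X\to\g^*$ be the moment map. It is finite, with image
$\overline\Orb$.

\subsection{From modules to sheaves}
Let $\xi\in(\q^*)^H$. An \emph{$(H,\xi)$-module} is a finite dimensional $\Walg$-module
with a compatible rational action of $H$ whose differential is $x\mapsto x-\xi(x)$,
$x\in\q\subset\Walg$. A linearizable irreducible module $V$ is a $(Q_V,\xi)$-module for
some $\xi$. Indeed, by Schur's lemma the two actions of $\q$ differ by scalars.

For $(H,\xi)$-modules $V_1,V_2$ put
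$\mathbf N=\Weyl_\hbar^\wedge\otimes\Hom(V_1,V_2)$. By (W1) this is a graded
$\U_\hbar^\wedge$-bimodule. The generators of $\Walg$ have degree at least $2$, so $\g$
acts on $\mathbf N$ by $\hbar^{-2}\ad$. On $\q$ this action is the differential of the
$H$-action, since the two occurrences of $\xi$ cancel. The nilradical of the centralizer
of $e$ acts by operators of positive Kazhdan degree that preserve the adic filtration. So
its action integrates, and $\mathbf N$ is a pro-finite-dimensional
$(\g,\widetilde H)$-module.

The associated bundle $G\times^{\widetilde H}\mathbf N$ on $\tO$ has a flat connection.
Let $\N(V_1,V_2)$ be its sheaf of flat sections. For $V_1=V_2$ this is the construction of
\cite[Section 3.3]{LP}.

Let $\V$ be the homogeneous vector bundle on $\tO$ with fiber $\Hom(V_1,V_2)$. The
quotient $\mathbf N/\hbar\mathbf N$ is a $(\g,\widetilde H)$-equivariant module over the
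completed local ring of $\tO$, with this fiber. So its associated bundle is the jet bundle
of $\V$, whose de Rham complex resolves $\V$. Induction on powers of $\hbar$ gives the
following.
\begin{itemize}
\item The sheaf $\N=\N(V_1,V_2)$ is flat and complete over $\C[[\hbar]]$, and
$\N/\hbar\N=\V$.
\item It is a $G\times\C^\times$-equivariant sheaf of $\U_\hbar$-bimodules. The
differential of the $G$-action is $\hbar^{-2}\ad$.
\item There are associative compositions
$\N(V_2,V_3)\otimes\N(V_1,V_2)\to\N(V_1,V_3)$. Modulo $\hbar$ they are the compositions of
linear maps.
\end{itemize}

Let $\Bim_\hbar$ be the $\C^\times$-finite part of $\Gamma(\N)$, and put
$\Bim(V_1,V_2)=\Bim_\hbar/(\hbar-1)$. Put $P=\Gamma(\tO,\V)$. This is a finitely generated
reflexive $\C[X]$-module. Let $P_m\subset P$ be the image of $\Gamma(\N/\hbar^m\N)$. The
$P_m$ form a decreasing chain of $G$-stable $S(\g)$-submodules, all equal to $P$ over
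$\Orb$. All graded components involved are finite dimensional, so
\begin{equation}\label{eq_gr}
\gr\Bim(V_1,V_2)=\bigcap_mP_m.
\end{equation}
In particular, $\Bim(V_1,V_2)$ is a Harish-Chandra bimodule. We call it \emph{full} if its
associated graded equals $P$ over $\Orb$.

\begin{Lem}\label{Lem_sections}
\begin{enumerate}
\item If $\Bim(V_1,V_2)\ne0$, there are a finite dimensional $G$-submodule
$E\subset\Bim(V_1,V_2)$ and a nonzero homomorphism $E\star V_1\to V_2$.
\item If there is a nonzero $H$-equivariant homomorphism $E\star V_1\to V_2$ for some $E$,
then $\Bim(V_1,V_2)\ne0$.
\item If $V$ is irreducible and $H=Q_V$, then $\Bim(V,V)$ is full.
\end{enumerate}
\end{Lem}
\begin{proof}
Evaluation at the base point is an injective map of bimodules $\Bim_\hbar\to\mathbf N$.
Complete it and pass to the centralizers of $\Weyl_\hbar^\wedge$. If $\Bim\neq0$, we get a
nonzero bimodule map $\Bim_\dagger\to\Hom(V_1,V_2)$. Take $E$ to generate $\Bim$. Then
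$(E\otimes\U)_\dagger$ surjects onto $\Bim_\dagger$, and (1) follows from (W2).

Conversely, a homomorphism as in (2) gives a bimodule map
$(E\otimes\U)_\dagger\to\Hom(V_1,V_2)$. Pass to completed Rees modules and tensor with
$\Weyl^\wedge_\hbar$. Restricting to the generating subspace $E$, we get a nonzero
homogeneous $(\g,\widetilde H)$-map $\phi:E\to\mathbf N$. For $v\in E$, the function
$g\mapsto\phi(g^{-1}v)$ is a flat section. This proves (2).

By (W3), the algebra $\U/\Ann(V)^\dagger$ embeds in $\Bim(V,V)$. Its multiplicity is
$[Q:H](\dim V)^2$, which is the multiplicity of $P$. Together with $G$-equivariance this
proves (3).
\end{proof}

\subsection{Restriction to slices}\label{SS_slices}
For each orbit $\Orb'\subset\overline\Orb$ of codimension $2$, fix an
$\mathfrak{sl}_2$-triple $(e',h',f')$ with $e'\in\Orb'$. Let $Q'$ be its centralizer and
$S'$ its Slodowy slice. With the Kazhdan grading, each connected component $\Sigma$ of
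$\mu^{-1}(S')$ is a surface as in Subsection \ref{SS_defect}, and
$\Sigma^\times=\Sigma\cap\tO$. We call these components the \emph{slices} of $X$. Let
$Q_\Sigma$ be the stabilizer of $\Sigma$ in $Q'$.

Grade $\g$ by $\ad h'$. Put $\m'=\g_{\le-2}$, $N'=\exp\g_{\le-1}$ and $\psi=(e',\cdot)$. By
\cite{GG}, we have $\psi+\m'^\perp\cong N'\times S'$, and this affine subspace is
transversal to all $G$-orbits. For a $G$-equivariant $\U_\hbar$-bimodule $Z$ killed by a
power of $\hbar$, put
\[
\overline Z=Z\big/\sum_{x\in\m'}Z\,(x-\psi(x)),\qquad\Red Z=\overline Z^{N'}.
\]
If $\hbar Z=0$, these are the restrictions of $Z$ to $\psi+\m'^\perp$ and to $S'$. In this
case transversality kills the higher Koszul homology of $Z$, and the product decomposition
kills the higher $N'$-cohomology of $\overline Z$. By induction on the power of $\hbar$,
both functors are exact.

The same definitions apply to the sheaves $\N_m=\N/\hbar^m\N$. Take the inverse limit of
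the $\Red\N_m$, restrict to $\Sigma^\times$, take Kazhdan-finite sections and set
$\hbar=1$. We get a complete filtered $Q_\Sigma$-equivariant sheaf $\N_\Sigma(V_1,V_2)$
with associated graded $\V|_{\Sigma^\times}$. Compositions descend to these sheaves. As in
Section \ref{S_local}, the \emph{defect} of $\N_\Sigma$ is the codimension of
$\gr\Gamma(\N_\Sigma)$ in $\Gamma(\V|_{\Sigma^\times})$. Slices conjugate under $Q'$ give
the same defect.

The next proposition adapts the extension result of \cite{L7}.

\begin{Prop}\label{Prop_ext}
The bimodule $\Bim(V_1,V_2)$ is full if and only if $\N_\Sigma(V_1,V_2)$ has finite defect
for every slice $\Sigma$. If $\V=\Str$, then $\gr\Bim(V_1,V_2)=\C[X]$ if and only if all
these defects vanish.
\end{Prop}
\begin{proof}
{\it Step 1.} The natural maps
$\overline{H^i(\tO,\N_m)}\to H^i(\tO,\overline{\N}_m)$ are isomorphisms. For $m=1$ this
follows from transversality and $G$-equivariance, and for general $m$ from the five lemma.
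Taking $i=0$, we see that $\Red$ commutes with $\Gamma$ on $\N_m$.

Since $\Red$ is exact, $P_m|_{S'}$ is the image of $\Gamma(\Red\N_m)$ in
$P|_{S'}=\Gamma(\Red\N_1)$. As in \eqref{eq_gr}, the intersection of these images is
$\bigoplus_\Sigma\gr\Gamma(\N_\Sigma)$, the sum being over the slices above $S'$. So the
sum of their defects equals
\begin{equation}\label{eq_defects}
\sup_m\ \dim\,(P/P_m)|_{S'}.
\end{equation}
Since $P_m\supset\gr\Bim$, both ``only if'' statements follow.

{\it Step 2.} Now let all defects be finite. Let $Y$ be the union of the orbits of
codimension at least $4$ in $\overline\Orb$. By \eqref{eq_defects}, there is $m_0$ such that
$P_m/P_{m+1}$ is supported on $Y$ for all $m>m_0$.

Put $\mathsf H=H^1(\tO,\V)$. Let $T_m\subset\mathsf H$ be the image of the connecting map
for $0\to\V\to\N_{m+1}\to\N_m\to0$, with $T_0=0$. The $T_m$ form an increasing chain of
finitely generated $G$-equivariant $S(\g)$-modules supported on
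$\partial=\overline\Orb\setminus\Orb$. Moreover,
\[
T_m/T_{m-1}\cong P_m/P_{m+1}.
\]
Hence $T_m/T_{m_0}\subset H^0_Y(\mathsf H/T_{m_0})$ for all $m\ge m_0$. It is enough to show
that this local cohomology module is finitely generated. Then both chains stabilize, and
$\Bim$ is full by \eqref{eq_gr}.

{\it Step 3.} We have $H^0_\partial(P)=H^1_\partial(P)=0$ and $\mathsf H=H^2_\partial(P)$. So
$H^0_Y(\mathsf H)=H^2_Y(P)$, and there is an exact sequence
\[
H^2_Y(P)\to H^0_Y(\mathsf H/T_{m_0})\to H^1_Y(T_{m_0}).
\]
We use Grothendieck's finiteness theorem \cite[Expos\'e VIII]{SGA}. For a finitely generated
$S(\g)$-module $Z$, it says that $H^i_Y(Z)$ is finitely generated provided
\[
\operatorname{depth}Z_z+\operatorname{codim}(Y\cap\bar z,\bar z)>i
\quad\text{for all scheme points }z\notin Y.
\]
This holds for $Z=P$ and $i=2$, because $P$ is reflexive on $X$ and $Y$ has codimension at
least $4$. It also holds for $Z=T_{m_0}$ and $i=1$. Indeed, the associated points of
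$T_{m_0}$ outside $Y$ are generic points of orbits $\Orb'$ of codimension $2$, and $Y$ has
codimension at least $2$ in $\overline{\Orb'}$. This proves the first statement.

If all defects vanish, we can take $m_0=0$. If also $P=\C[X]$, then $H^2_Y(P)=0$, since $X$
has symplectic singularities and is therefore Cohen--Macaulay. So all $T_m$ vanish and
$P_m=P$ for all $m$.
\end{proof}

\subsection{Quantizations of covers}\label{SS_chi}
We use the following results of Namikawa and Losev. See
\cite[Lemma 2.8, Theorem 3.4, Remark 3.6]{L6} and the summary in \cite[Section 2.3]{L7}. For
the $G$-action see \cite[Section 4]{LMM}.
\begin{enumerate}
\item[(Q1)] The variety $X$ is a conical symplectic singularity. Put
\[
\Par_H=\Par_0\oplus\bigoplus_\Sigma(\h_\Sigma^*)^{Q_\Sigma},\qquad
\Par_0=H^2(X^{reg},\C),
\]
where $\Sigma$ runs over representatives of the $Q'$-conjugacy classes of slices. There is a
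flat filtered $\C[\Par_H]$-algebra, with $\Par_H^*$ in degree $2$, whose fibers $A_\lambda$ are
the filtered quantizations of $\C[X]$. It has a Hamiltonian $G$-action.
\item[(Q2)] If $A_\lambda\cong A_{\lambda'}$ as quantizations, then $\lambda$ and $\lambda'$
have the same component in $\Par_0$.
\item[(Q3)] The slice algebra of $A_\lambda$ at $\Sigma$ is the quantization of $\C[\Sigma]$
whose parameter is the component $\lambda_\Sigma$ of $\lambda$.
\end{enumerate}

In the references, (Q1) is stated with the fundamental groups of the symplectic leaves of
codimension $2$. Such a leaf is a $G$-orbit up to codimension $2$, so its fundamental group is
$\pi_0(Q_\Sigma)$. Smooth slices contribute nothing to $\Par_H$. The slice algebra in (Q3) is
computed by the functor $\Red$; see \cite[Section 3.5]{L2}.

Complete the Rees algebra of $A_\lambda$ at the base point of $\tO$. The map from
$\U_\hbar^\wedge$ restricts to an isomorphism of $\Weyl_\hbar^\wedge$ onto this completion, as it
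does so modulo $\hbar$. Therefore $\Walg_\hbar^\wedge$ maps to the center $\C[[\hbar]]$. This map
is $H\times\C^\times$-equivariant, so it defines an $H$-invariant character $\chi_\lambda$ of
$\Walg$. We use the same symbol for the 1-dimensional module.

Put $\beta(\lambda)=\chi_\lambda|_\q$. With the trivial action of $H$, the module $\chi_\lambda$
is an $(H,\beta(\lambda))$-module. By construction $\Bim(\chi_\lambda,\chi_\lambda)=A_\lambda$. By
Proposition \ref{Prop_ext} and (Q3), the sheaf $\N_\Sigma(\chi_\lambda,\chi_\lambda)$ is a
quantization of $\Sigma^\times$ with zero defect and parameter $\lambda_\Sigma$.

\section{Proofs of the main results}\label{S_proof}
\subsection{Prescribing the restriction to $\q$}
Suppose that $\beta(\lambda^0)=\xi$, and write $\chi^0=\chi_{\lambda^0}$. For an
$(H,\xi)$-module $V$ put
\[
M_\Sigma(V)=\N_\Sigma(\chi^0,V).
\]
This is a bundle of rank $\dim V$ over $\N_\Sigma(\chi^0,\chi^0)$. Composition gives an
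isomorphism
\begin{equation}\label{eq_hom}
\N_\Sigma(V_1,V_2)\cong\sHom(M_\Sigma(V_1),M_\Sigma(V_2)),
\end{equation}
as one checks on associated graded sheaves. In particular, if $\beta(\lambda)=\xi$, then
$M_\Sigma(\chi_\lambda)$ is a normalized line bundle with parameter $\lambda_\Sigma$.

\begin{Lem}\label{Lem_beta}
The map $\beta$ sends each coset of $\Par_0$ bijectively onto $(\q^*)^H$.
\end{Lem}
\begin{proof}
The construction of $\chi_\lambda$ can be carried out over $\C[\Par_H]$. It gives a filtered
homomorphism $\Walg\to\C[\Par_H]$. Since $\q$ has degree $2$, the map $\beta$ is affine. The
complement of $\tO$ in $X^{reg}$ has codimension at least $2$, and $G$ is simply connected and
semisimple. Hence
\[
\dim\Par_0=\dim H^2(G/\widetilde H,\C)=\dim(\q^*)^H.
\]
So it suffices to prove injectivity.

Let $\lambda-\lambda^0\in\Par_0$ and $\beta(\lambda)=\beta(\lambda^0)$. By Lemma \ref{Lem_rigid},
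every $M_\Sigma(\chi_\lambda)$ is a trivial line bundle, so it has zero defect. By Proposition
\ref{Prop_ext}, $\gr\Bim(\chi^0,\chi_\lambda)=\C[X]$. An element with symbol $1$ is then a free
generator of this bimodule over $A_\lambda$ and over $A_{\lambda^0}$. It defines an isomorphism of
quantizations $A_\lambda\cong A_{\lambda^0}$. By (Q2), $\lambda=\lambda^0$.
\end{proof}

\subsection{Linkage of normalized line bundles}
To control the action of $Q_\Sigma$ we need to know when two normalized line bundles are linked.
Let $W_\Sigma^a$ be the semidirect product of $W_\Sigma$ with the root lattice in $\h_\Sigma^*$.

\begin{Lem}\label{Lem_affine}
Suppose that $\Gamma\ne1$ and $d_1=d_2$. Normalized line bundles $L,L'$ with parameters $\nu,\nu'$
are linked if and only if $\nu'\in W^a_\Sigma\nu$.
\end{Lem}
\begin{proof}
By Lemma \ref{Lem_rigid}, the line bundle $\sHom(L,L')$ over $\sEnd L$ depends only on $\nu$ and
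$\nu'$. So we may compute in any example. As in \cite{L7}, take $\g$ simple of the same ADE type as
$\Gamma$, let $e$ be regular, and let $H=Q=Z(G)$.

Then $X$ is the nilpotent cone, its only slice is $\Sigma$, and $\Par_H=\h_\Sigma^*$ is the dual
Cartan subalgebra of $\g$. The algebra $A_\nu$ is the central reduction of $\U$ at $\nu$
\cite[Section 2.3]{L7}. So $\chi_\nu$ is the character of $\Walg=Z(\U)$ with Harish-Chandra
parameter $\nu$.

By Proposition \ref{Prop_ext}, $L$ and $L'$ are linked if and only if $\Bim(\chi_\nu,\chi_{\nu'})$ is
full. Since $\V=\Str_\Orb$, this just means that the bimodule is nonzero. The center of $G$ acts
trivially on it. By Lemma \ref{Lem_sections}, it is nonzero if and only if $\chi_{\nu'}$ is a quotient
of $E\star\chi_\nu$ for some $E$ with weights in the root lattice.

By \cite[Theorem 4.6]{Ko}, the composition factors of $E\star\chi_\nu$ are the $\chi_{\nu+\gamma}$, where
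$\gamma$ runs over the weights of $E$. Each of them is a quotient, because $\Walg$ is commutative.
\end{proof}

\subsection{Completion of the proofs}
\begin{proof}[Proof of Theorem \ref{Thm_main}]
Put $H=Q_V$ and regard $V$ as an $(H,\xi)$-module. By Lemma \ref{Lem_beta} there is $\lambda^0$ with
$\beta(\lambda^0)=\xi$. So the bundles $M_\Sigma(V)$ are defined.

{\it Step 1.} The bimodule $\Bim(V,V)$ is full by Lemma \ref{Lem_sections}(3). By Proposition
\ref{Prop_ext} and \eqref{eq_hom}, each $M_\Sigma(V)$ is algebraic. By Theorem \ref{Thm_local}, it is
linked to a normalized line bundle $L_\Sigma$. Let $\nu\in\h_\Sigma^*$ represent its parameter.

{\it Step 2.} We find $\nu_\Sigma\in(\h_\Sigma^*)^{Q_\Sigma}$ such that every normalized line bundle with
parameter $\nu_\Sigma$ is linked to $L_\Sigma$. If $Q_\Sigma$ acts trivially on $\h_\Sigma^*$, take
$\nu_\Sigma=\nu$ and use Lemma \ref{Lem_rigid}.

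Otherwise $\Gamma\ne1$, and also $d_1=d_2$. Indeed, if $d_1\ne d_2$, then $\Gamma$ is diagonal, and a
graded automorphism of $\Sigma$ lifts to an automorphism of $\C^2$ with diagonal linear part. The lift
centralizes $\Gamma$, so the automorphism acts trivially on the McKay graph.

An element $s\in Q_\Sigma$ acts on $\h^*_\Sigma$ by a diagram automorphism. It preserves $M_\Sigma(V)$.
So it takes $L_\Sigma$ to a normalized line bundle linked to $M_\Sigma(V)$, with parameter $s\nu$. By
Lemma \ref{Lem_affine}, the orbit $W_\Sigma^a\nu$ is $Q_\Sigma$-stable.

This orbit has a unique point $\nu_\Sigma$ with the following two properties. Its real part lies in the
closed fundamental alcove. Its imaginary part is dominant for the reflection group fixing the real
part, with respect to the walls of that alcove. Diagram automorphisms preserve both conditions, so
$\nu_\Sigma$ is fixed by $Q_\Sigma$. It has the required property by Lemma \ref{Lem_affine}.

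{\it Step 3.} By Lemma \ref{Lem_beta}, there is $\lambda\in\Par_H$ with $\beta(\lambda)=\xi$ and
$\lambda_\Sigma=\nu_\Sigma$ for all representatives $\Sigma$. By Steps 1 and 2,
$M_\Sigma(\chi_\lambda)$ is linked to $M_\Sigma(V)$. By \eqref{eq_hom} and Lemma \ref{Lem_link}, both
$\N_\Sigma(\chi_\lambda,V)$ and $\N_\Sigma(V,\chi_\lambda)$ have finite defect. The same then holds for the
conjugate slices.

By Proposition \ref{Prop_ext}, the bimodules $\Bim(\chi_\lambda,V)$ and $\Bim(V,\chi_\lambda)$ are full.
Lemma \ref{Lem_sections}(1) gives nonzero maps $E\star\chi_\lambda\to V$ and
$E'\star V\to\chi_\lambda$. They are surjective because their targets are irreducible.
\end{proof}

Corollary \ref{Cor_class} follows at once.

\begin{proof}[Proof of Corollary \ref{Cor_ideal}]
Take $\lambda$ as above, and put $\Bim=\Bim(\chi_\lambda,V)$ and $n=\dim V$. This is a
$\U$-$A_\lambda$-bimodule. Since it is full, $\Bim_\hbar$ generates $\mathbf N$ as a right
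$\U_\hbar^\wedge$-module. So its left annihilator is $J$, by (W3).

The inclusion $\gr\Bim\subset P$ shows that $\Bim$ is torsion free of rank $n$ over the domain
$A_\lambda$. So its right annihilator is $\ker(\U\to A_\lambda)=\Ann(\chi_\lambda)^\dagger$. This proves
(1). The same inclusion shows that every nonzero left submodule of $\Bim$ has Gelfand--Kirillov dimension
$\dim\Orb$. Hence $\Bim$ is also torsion free over $\U/J$.

Put $D=\Frac A_\lambda$ and write $\Frac(\U/J)=\Mat_r(D')$ with $D'$ a skew field. An injective
endomorphism of a module of finite length is bijective. Applying this on both sides, we get
\[
\Frac(\U/J)\otimes_{\U/J}\Bim=\Bim\otimes_{A_\lambda}D\cong D^n.
\]
So $\Mat_r(D')$ embeds in $\Mat_n(D)$, whence $r\le n$. By (W3), the length of $D^n$ over $\Mat_r(D')$ is
\[
r\,\frac{\mult\Bim}{\mult(\U/J)}=r\,\frac{[Q:H]\,n}{[Q:H]\,n^2}=\frac rn .
\]
Hence $r=n$ and $D^n$ is the simple module. Its commutant $D'$ contains $D$, and $D^n$ has dimension $n$
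over both. So $D'=D$.
\end{proof}

\begin{Rem}\label{Rem_sharp}
A character $\chi$ of $\Walg$ vanishes on $[\q,\q]$. The bimodule $(E\otimes\U)_\dagger$ is
$Q$-equivariant, so the action of $[\q,\q]$ on $E\star\chi$ integrates to the derived subgroup of
$Q^\circ$. The same holds for every composition factor. In Premet's examples in type $C$, analyzed in
\cite[Section 4]{LP}, the group $Q^\circ$ is special orthogonal and $V$ has the multiplier of a spinor
representation. When $Q^\circ$ is semisimple, such a module occurs in no translate of a 1-dimensional
module. So Theorem \ref{Thm_main} fails without the linearizability hypothesis.
\end{Rem}

\end{document}
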